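\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\def\R{\mathbb R}
\def\d{\,\mathrm{d}}
\def\M{\mathcal M}
\def\HH{\mathcal H}
\def\G{\mathcal G}
\def\F{\mathcal F}
\def\RR{\mathcal R}

\begin{document}

\title[Cooling in expanding flows]{Adiabatic and anomalous cooling for the Boltzmann equation in expanding flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider homoenergetic solutions of the Boltzmann equation with soft potentials which describe an anisotropic expansion. James, Nota and Vel\'azquez conjectured that collisions eventually dominate in such flows, so that the gas becomes Maxwellian and its temperature obeys the adiabatic law. Let $\gamma<0$ be the homogeneity of the kernel and $2s$ the order of its angular singularity. We prove the conjecture for planar dilatation when $\gamma+2s>0$, for rapidly decaying data of any size. We show that the adiabatic law fails, for every solution of finite energy and entropy, when $\gamma+2s<0$, when the planar expansion contains shear, and when the expansion is cylindrical. For planar dilatation with $-2<\gamma<-2s$ and data with a Gaussian moment, the true law is $T(t)=\exp(-(\log t)^{\beta+o(1)})$ with $\beta=2/(2-2s-\gamma)$.

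\smallskip
\noindent\textbf{Keywords.} Boltzmann equation, homoenergetic solutions, soft potentials, long-time asymptotics, cooling rate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Physical motivation and setting of the problem}

According to the Euler equations, the temperature $T$ and the density $n$ of an expanding monatomic gas are related by the \emph{adiabatic law} $T\propto n^{2/3}$. This presupposes that collisions maintain local equilibrium, although the gas becomes ever more dilute. The \emph{homoenergetic solutions} of Galkin and Truesdell \cite{Ga,Tr}, whose bulk velocity is linear in space, allow one to test this on the full Boltzmann equation.

James, Nota and Vel\'azquez classified these flows and derived their long-time behavior, mostly by formal expansions \cite{JNV1,JNV2,JNV3}. For Maxwell molecules and small deformations the behavior is self-similar \cite{JNV1,BNV}. In two other situations collisions are expected to prevail over the deformation \cite{JNV2}:
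\begin{itemize}
\item[--] A gas with \emph{hard} potentials is sheared. It heats up, and its collision frequency grows. Rigorous results near a Maxwellian were obtained by Kepka \cite{Ke} and by Duan and Liu \cite{DL}.
\item[--] A gas with \emph{soft} potentials, of homogeneity $\gamma<0$, expands at a rate of order $1/t$. It cools down, and its collision frequency is $nT^{\gamma/2}$. Under the adiabatic law this is much larger than $1/t$ for every $\gamma<0$ in a planar expansion, and for $\gamma<-3/2$ in a cylindrical one.
\end{itemize}
This paper deals with the second situation. The conjecture of \cite{JNV2} is a positive answer to the following two questions.
\begin{itemize}
\item[(Q1)] Does the temperature follow the adiabatic law as $t\to\infty$?
\item[(Q2)] Does the velocity distribution, rescaled by its temperature, converge to the Maxwellian?
\end{itemize}
Recent works study well-posedness and stability under dilatation and shear \cite{LPZ}, strong shear \cite{NV}, and the Landau equation \cite{CGN}, for which the long-time behavior is discussed heuristically. We know of no rigorous answer to (Q1) or (Q2) for the flows considered here. It turns out that the answers depend on the angular singularity of the kernel, which plays no part in the formal argument.

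\subsection{The equation at stake}

Let $A$ be a $3\times3$ matrix with $\det(I+tA)>0$ for $t\ge0$, and set
$$L(t)=A(I+tA)^{-1},\qquad n(t)=\det(I+tA)^{-1}.$$
The function $n(t)h(t,v-L(t)x)$ solves the Boltzmann equation if and only if
\begin{equation}\label{BE}
\partial_th=\operatorname{div}_v(L(t)v\,h)+n(t)\,Q(h,h),\qquad h(0)=h_0 .
\end{equation}
We take $h_0$ to be a probability density on $\R^3$ with zero mean. The initial number density is absorbed into the kernel. We consider the following flows.
\begin{itemize}
\item[$(\mathrm P_K)$] \emph{Planar expansion:} $Av=v_3\,(0,K,1)$ with $K\in\R$. Then $L=A/(1+t)$ and $n=1/(1+t)$. The case $K=0$ is planar dilatation, and $K\ne0$ is planar shear. Up to a rotation and a change of time unit, this covers every matrix of rank one with positive trace.
\item[$(\mathrm C)$] \emph{Cylindrical expansion:} $0$ is an algebraically simple eigenvalue of $A$. Then $n\asymp(1+t)^{-2}$ and $|L|\le C/(1+t)$.
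\end{itemize}

Write $u=v-v_*$ and
$$v'=\frac{v+v_*}2+\frac{|u|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|u|}2\sigma,\qquad\cos\theta=\frac u{|u|}\cdot\sigma,\qquad\sigma\in\mathbb S^2 .$$
The kernel is $B=|u|^{\gamma}b(\theta)$, supported as usual in $\theta\le\pi/2$, with
$$a:=-\gamma\in(0,3).$$
We assume either $b(\theta)\asymp\theta^{-2-2s}$ with $s\in(0,1)$, or $b\asymp1$. In the second (cutoff) case we set $s=0$. In both cases $b$ is bounded below on $(0,\pi/2]$, and
\begin{equation}\label{ang}
\int_{\mathbb S^2}\min(1,y\theta^2)\,b\d\sigma\asymp y^s\qquad(y\ge1).
\end{equation}
The collision operator is defined by
$$\int Q(h,h)\varphi=\frac12\iint\Delta\varphi\;hh_*,\qquad\Delta\varphi(v,v_*)=\int_{\mathbb S^2}B\,(\varphi'+\varphi'_*-\varphi-\varphi_*)\d\sigma,$$
where the azimuthal integration is performed first. If $|D^2\varphi|\le1$ on the ball of diameter $[v,v_*]$, Taylor's formula gives
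\begin{equation}\label{taylor}
|\varphi'+\varphi'_*-\varphi-\varphi_*|\le C\theta|u|^2,\qquad|\Delta\varphi|\le C|u|^{2-a}.
\end{equation}
The entropy is $H(h)=\int h\log h$, and its production is
\begin{equation}\label{D}
D(h)=\frac14\iiint B\,(h'h'_*-hh_*)\log\frac{h'h'_*}{hh_*}\ge\iiint B\Big(\sqrt{h'h'_*}-\sqrt{hh_*}\Big)^2 .
\end{equation}

\begin{defi}
A \emph{solution} is a weakly continuous family $(h(t))_{t\ge0}$ of probability densities, with locally bounded energy and $H(h_0)<\infty$, with the following properties. The integral $\iint|u|^{2-a}hh_*$ is locally integrable in time (this is automatic if $a\le2$). Equation \eqref{BE} holds against every test function with Lipschitz gradient. Finally, for $t_0=0$ and all $t\ge t_0$,
\begin{equation}\label{Hthm}
H(h(t))+\int_{t_0}^tnD(h)\le H(h(t_0))+\int_{t_0}^t\operatorname{tr}L .
\end{equation}
The solution is \emph{dissipative} if \eqref{Hthm} also holds for almost every $t_0>0$.
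\end{defi}

This is the usual notion of weak solution. For $a\le2$ and data with a finite fourth moment, it is the one produced by the truncation and compactness method of \cite{Vi}, which a linear drift does not affect. Smooth, rapidly decaying solutions are dissipative. Our statements apply to every solution, and we use no uniqueness or regularity theory.

\subsection{Self-similar variables}

Following \cite{ABL}, we rescale the solution by its own temperature:
$$T(t)=\frac13\int|v|^2h(t,v)\d v,\qquad h(t,v)=T^{-3/2}\,\psi\big(t,v/\sqrt T\big).$$
At all times $\psi$ has the mass, momentum and energy of $\M(\xi)=(2\pi)^{-3/2}e^{-|\xi|^2/2}$. Its relative entropy is
\begin{equation}\label{relent}
\HH=\int\psi\log\frac\psi\M=H(h)+\frac32\log(2\pi eT)\ge0,
\end{equation}
and the temperature is recovered from $\psi$ through
\begin{equation}\label{Tlaw}
\frac{\mathrm d}{\mathrm dt}\log T=-\frac23\int\xi\cdot L(t)\xi\;\psi\d\xi .
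\end{equation}
(If $A$ is invertible, then $L=I/t+O(t^{-2})$ and \eqref{Tlaw} gives the adiabatic law at once. This is why we only discuss anisotropic expansions.)

We use the clock $\tau=\int_0^tn$. It equals $\log(1+t)$ for $(\mathrm P_K)$ and stays bounded for $(\mathrm C)$. For the flow $(\mathrm P_0)$ we obtain the conservative, non-autonomous system
\begin{equation}\label{resc}
\begin{gathered}
\partial_\tau\psi=\partial_3(\xi_3\psi)-\frac{1-\Pi}3\operatorname{div}(\xi\psi)+T^{-a/2}Q(\psi,\psi),\\
\frac{\mathrm d}{\mathrm d\tau}\log\big(e^{2\tau/3}T\big)=\frac23\,\Pi,\qquad\Pi:=1-\int\xi_3^2\,\psi\d\xi .
\end{gathered}
\end{equation}

\subsection{Notations}

A dot denotes $\mathrm d/\mathrm d\tau$, and differential inequalities are understood in integrated form. We set
$$M_p=\int|v|^ph,\qquad E=M_2=3T,\qquad P=\int v_3^2h,\qquad D=D(h).$$
The positive constants $c,C$ may depend on $B$, $A$ and the solution, but never on time. We write $x\asymp y$ if $cy\le x\le Cy$. For $\kappa>0$ we put
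$$\beta(\kappa)=\frac{\kappa}{\kappa(1-s)+a},\qquad\beta_*=\beta(2)=\frac2{2-2s-\gamma}.$$
Thus $\beta(\kappa)<1$ if and only if $\kappa s<a$.

\subsection{Main results}

\begin{theo}[Adiabatic cooling]\label{th1}
Consider the flow $(\mathrm P_0)$ with $\gamma+2s>0$. Assume that
\begin{equation}\label{tail}
\int e^{\lambda_0|v|^\kappa}h_0\d v<\infty
\end{equation}
for some $\lambda_0>0$ and $\kappa>|\gamma|/s$. For every solution there is $\Theta\in(0,\infty)$ such that, as $t\to\infty$,
$$T(t)=\Theta\,t^{-2/3}\big(1+O(t^{-|\gamma|/6})\big),\qquad\frac1t\int_t^{2t}\HH\to0 .$$
If the solution is dissipative, then $\HH(t)\to0$, and hence $\psi(t)\to\M$ in $L^1(\R^3)$.
\end{theo}

\begin{theo}[Failure of the adiabatic law]\label{th2}
Let $-3<\gamma<0$ and let $h$ be any solution.
\begin{enumerate}
\item For $(\mathrm P_0)$ with $\gamma+2s<0$, one has $\beta_*<1$ and
$$\limsup_{t\to\infty}\,e^{(\log t)^\beta}\,T(t)=\infty\qquad\text{for every }\beta>\beta_* .$$
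\item For $(\mathrm P_K)$ with $K\neq0$, one has $\limsup_{t\to\infty}(\log t)^C\,T(t)=\infty$ for some $C$.
\item For $(\mathrm C)$, one has $\limsup_{t\to\infty}T(t)>0$.
\end{enumerate}
In each case $T$ is not bounded by any negative power of $t$, and $\psi(t)$ does not converge to $\M$, even weakly.
\end{theo}

\begin{theo}[Anomalous cooling]\label{th3}
Consider a solution for the flow $(\mathrm P_0)$ with $-2<\gamma<0$.
\begin{enumerate}
\item If $\gamma+2s<0$ and \eqref{tail} holds with $\kappa=2$, then
$$T(t)=\exp\big(-(\log t)^{\beta_*+o(1)}\big).$$
\item If $ce^{-C|v|^\kappa}\le h_0\le Ce^{-c|v|^\kappa}$ with $0<\kappa<2$ and $\kappa s<|\gamma|$, then $-\log T(t)\asymp(\log t)^{\beta(\kappa)}$ for large $t$.
\end{enumerate}
\end{theo}

Some comments are in order.
\begin{itemize}
\item[--] Theorem \ref{th1} requires no smallness. The datum may be far from equilibrium, and the gas may initially be almost collisionless. Theorem \ref{th3}(2) shows that the threshold $|\gamma|/s$ for the tail exponent is optimal.
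\item[--] For a repulsive potential $|x|^{-\nu}$ one has $\gamma=1-4/\nu$ and $s=1/\nu$. In planar dilatation the conjecture is therefore true for $2<\nu<4$ and false for $1<\nu<2$. With angular cutoff it is false for every $\gamma<0$. The threshold $\gamma+2s=0$ is also the one for a spectral gap of the linearized operator \cite{GS}, and for $s=0$ the exponent $\beta_*$ is Caflisch's exponent \cite{Ca}.
\item[--] We do not settle the borderline case $\gamma+2s=0$ of $(\mathrm P_0)$. Also, Theorems \ref{th2} and \ref{th3} concern the actual temperature, and their lower bounds come from rare fast particles. They do not exclude a Maxwellian core at some lower temperature.
\end{itemize}

\subsection{Strategy of the proof and novelty of the approach}

The plan comes from the work of Alonso, Bagland and Lods on ballistic annihilation \cite{ABL}. One rescales the solution by its own moments, so that the equation becomes conservative at the cost of being non-autonomous. The entropy relative to a fixed Maxwellian then satisfies a perturbed $H$-theorem. The decay of the macroscopic quantities is read off only after the rescaled solution has been shown to converge. Here the rescaled statement is the following.

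\begin{theo}\label{thresc}
Under the assumptions of Theorem \ref{th1},
$$\int_0^\infty\big(D+|\Pi|\big)\d\tau<\infty\qquad\text{and}\qquad\lim_{\tau\to\infty}\int_\tau^{\tau+1}\HH=0 .$$
If the solution is dissipative, then $\HH(\tau)\to0$.
\end{theo}

Three points differ from \cite{ABL}.

1. There is no small parameter. Its role is played by $T^{a/2}$, which must first be shown to decay. Once it does, the forcing $\Pi$ in the $H$-theorem is absorbed by the entropy production, and no linearization is needed.

2. With soft potentials, high moments of $\psi$ are not created, and the rescaling amplifies them. We use weights which behave like $|v|^{\kappa J}$ for small $v$ and like $e^{\lambda|v|^\kappa}$ for large $v$. When $\kappa s>a$, collisions damp them at a rate which tends to infinity with $J$. This builds on the gain of order $m^s$ in non-cutoff Povzner inequalities \cite{Fo}, on the partial sums of \cite{ACGM}, and on the time-averaged moment bounds of \cite{CCL}.

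3. That tails slow down relaxation for soft potentials is known \cite{Ca,CCL}. Here they change the macroscopic law. We follow fast particles by means of convex functions of a quantity which the flow does not decrease. In the presence of shear, such a quantity can even be made to grow through collisions. Close encounters are handled with the entropy production, as in \cite{Vi}. Fast particles are always present because of a Gaussian-like lower bound. It is obtained by the iteration of Pulvirenti and Wennberg \cite{PW}, which \cite{ABL} carries out with a drift and which we adapt to weak solutions without cutoff.

\subsection{Organization of the paper}

Section \ref{s:mom} contains the moment estimates. Part 1 proves Theorem \ref{thresc}, and Part 2 proves the lower bounds on the temperature. The three main theorems are deduced in Section \ref{s:back}. The Gaussian-like lower bound is proved in Appendix \ref{s:app}.

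\section{Evolution of the moments}\label{s:mom}

In this section the flow is $(\mathrm P_0)$, $0<a<2$, and \eqref{tail} holds for some $\kappa\in(0,2)$. If $\varphi$ is radial and nondecreasing, the drift term has a sign, so that
\begin{equation}\label{rad}
\frac{\mathrm d}{\mathrm d\tau}\int\varphi h\le\iint_{|v_*|\le|v|}\Delta\varphi\;hh_* .
\end{equation}
Let $m\ge2$ and $\varphi_R(v)=\int_0^{|v|^2}m\min(x,R^2)^{m-1}\d x$. By \eqref{taylor}, $|\Delta\varphi_R|\le C_m(1+\varphi_R(v))$ for $|v_*|\le|v|$, uniformly in $R$. By Gronwall's lemma all moments are locally bounded in time. Hence test functions with polynomially bounded Hessian are admissible.

\subsection{Dissipation of energy}

The azimuthal mean of $v_3'^2+v_{*3}'^2-v_3^2-v_{*3}^2$ is $\frac14\sin^2\theta\,(|u|^2-3u_3^2)$. Therefore, for some $\mu>0$,
\begin{equation}\label{EP}
\dot E=-2P,\qquad\dot P=-2P+\mu\iint|u|^{-a}\big(|u|^2-3u_3^2\big)hh_* .
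\end{equation}
In particular $-2E\le\dot E\le0$.

\begin{lem}\label{l:energy}
For $p>2$ and $\delta>0$ there is $C$ such that, for all $\tau\ge0$,
$$E(\tau)^{p/2}\le\delta\int_\tau^{\tau+1}M_p+C\Big(E(\tau)^{p/2}-E(\tau+1)^{p/2}\Big).$$
\end{lem}

\begin{proof}
Put $\bar E=E(\tau)$. We may assume that $\int_\tau^{\tau+1}M_p\le\bar E^{p/2}/\delta$. On $[\tau,\tau+1]$ we have $\iint|u|^2hh_*=2E\ge2e^{-2}\bar E$. H\"older's inequality with the exponents $2-a<2<p$ then gives
$$\int_{\tau+1/3}^{\tau+2/3}\iint|u|^{2-a}hh_*\ge c_\delta\,\bar E^{1-a/2}.$$
Multiply the equation for $P$ by a smooth cutoff supported in $(\tau,\tau+1)$ and equal to $1$ on the middle third. Use $|u|^{-a}u_3^2\le|u_3|^{2-a}$ and Jensen's inequality. With $I=\int_\tau^{\tau+1}P\le E(0)$, we find
$$c_\delta\bar E^{1-a/2}\le CI+CI^{1-a/2}\le CI^{1-a/2}.$$
Hence $E(\tau+1)=\bar E-2I\le(1-c'_\delta)\bar E$, which proves the claim.
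\end{proof}

\subsection{A Povzner inequality}

\begin{lem}\label{l:pov}
Let $m\ge2$ be real, $r=|v_*|/|v|\le1$ and $w=mr^2$. With constants independent of $m$,
$$\Delta\big(|\cdot|^{2m}\big)(v,v_*)\le m^s|v|^{2m-a}\Big(-c+C\,w(1+w)(1+r^2)^m\Big).$$
\end{lem}

\begin{proof}
By homogeneity we take $|v|=1$. Let $\omega=\sin^2(\theta/2)\le1/2$, and let $\phi$ be the azimuth. Then
$$|v'|^2=x+\zeta\cos\phi,\qquad|v_*'|^2=y-\zeta\cos\phi,$$
where
$$x=1-\omega(1-r^2),\qquad y=r^2+\omega(1-r^2)\le x,\qquad\zeta=|v\wedge v_*|\sin\theta\le2\sqrt\omega\,\min(r,|u|).$$
Both squared speeds lie in $[0,1+r^2]$.

Suppose that $r\ge1/2$, and expand in the increment $|v'|^2-1=r^2-|v'_*|^2$. The first-order term has azimuthal mean $-m\omega(1-r^2)(1-r^{2m-2})\le0$. Since $1-r^2\le2|u|$, the remainder is at most $Cm^2(1+r^2)^m\omega|u|^2$. Thus $\Delta(|\cdot|^{2m})\le Cw^2(1+r^2)^m$. This suffices, because $w\ge1/2$.

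Suppose that $r<1/2$, so that $|u|\asymp1$. We have
$$x^m+y^m-1-r^{2m}=-m\int_0^{\omega(1-r^2)}\big((1-t)^{m-1}-(r^2+t)^{m-1}\big)\d t\le-c\min(1,m\omega).$$
Indeed, the integrand is nonnegative, and it is at least $\frac12(1-t)^{m-1}$ for $t\le\omega/4$. Expanding in $\zeta\cos\phi$, we see that the azimuthal mean of $|v'|^{2m}+|v_*'|^{2m}-x^m-y^m$ is at most $Cw\,m\omega\,(x+\zeta)^{m-2}$. Moreover,
$$m\omega\,(x+\zeta)^{m-2}\le C\min(1,m\omega)(1+w)(1+r^2)^m .$$
This is clear if $m\omega\le1$ or $\omega\le16r^2$, and otherwise it follows from $x+\zeta\le1-\omega/4$. We conclude by \eqref{ang}.
\end{proof}

For fixed $p=2m\ge4$, the last term in the bracket is at most $C_pr^2$. Inserting this in \eqref{rad} and using Chebyshev's inequality for $v_*$, we get
\begin{equation}\label{poly}
\dot M_p+c_pM_{p-a}\le C_pE^{(p-a)/2}.
\end{equation}

\subsection{Exponential moments}

Fix an integer $J_0\ge4/\kappa$. For $J\ge J_0$, $\lambda\in(0,1]$ and $z=\lambda|v|^\kappa$, set $p_J=\kappa J-a>2$ and
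$$\varphi_J=\sum_{j\ge J}\frac{z^j}{j!},\qquad\tilde\varphi_J=|v|^{-a}\sum_{j\ge J}j^s\frac{z^j}{j!},\qquad X_J=\int\varphi_Jh,\qquad Y_J=\int\tilde\varphi_Jh .$$
The mean of $j^s$ under a Poisson law conditioned on $j\ge J$ is at least $J^s$. It is also at least the unconditioned mean. Hence, with $c$ independent of $J$,
\begin{equation}\label{rate}
\tilde\varphi_J\ge c\,|v|^{-a}\max(J,\lambda|v|^\kappa)^s\,\varphi_J .
\end{equation}

\begin{prop}\label{p:exp}
There are $\lambda_1,c_0,C_*>0$ such that the following holds for $0<\lambda\le\lambda_1$.
\begin{enumerate}
\item $\int e^{\lambda|v|^\kappa}h\le2$ for all $\tau\ge0$.
\item $\dot X_J+c_0Y_J\le C_J\lambda^JE^{p_J/2}$ for every $J\ge J_0$.
\item For $J=J_0$, the function $W=X_J+C_*\lambda^JE^{p_J/2}$ satisfies, for every integer $i\ge0$,
$$W(i+1)+\frac{c_0}2\int_i^{i+1}Y_J+\lambda^JE(i)^{p_J/2}\le W(i).$$
\end{enumerate}
\end{prop}

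\begin{proof}
We truncate the series at $j=N$, keeping the same notation, and let $N\to\infty$ at the end. All constants are independent of $N$ and $\lambda$. Put $e_N(z)=\sum_{j\le N}z^j/j!$ and fix $\kappa/2<q<\vartheta<1$.

\emph{Step 1: summation.} For $m=\kappa j/2$ we have $(1+r^2)^m\le(1+\kappa r^2/2)^j$. By Bernoulli's inequality,
$$w(1+w)(1+r^2)^m\le C\,\Gamma_j,\qquad\Gamma_j:=jr^2(1+qr^2)^j .$$
Let $\bar\Gamma$ be the mean of $\Gamma_j$ over $J\le j\le N$ with the weights $j^sz^j/j!$. Since $\Gamma_j$ increases with $j$, we have $\bar\Gamma\le\Gamma_N\le Nr^2e^{qN}$. For the same reason, $\bar\Gamma$ is at most the mean over all $j\ge J$. Now
$$\sum_{j\ge J}j^p\frac{z^j}{j!}\asymp z^J(1+z)^{p-J}e^z,$$
with constants depending on $J$ and $p$. With $z_*=\lambda|v_*|^\kappa=r^\kappa z$, it follows that
$$\bar\Gamma\le C_Jr^2(1+z)e^{qr^2z}\le C_Jr^{2-\kappa}(1+z_*)e^{qz_*}.$$
Finally, $e_N(z_*)\ge c\,e^{\min(z_*,N)}$. The two bounds on $\bar\Gamma$ therefore give $\bar\Gamma\le C_Jr^{2-\kappa}e_N(z_*)^\vartheta$. By Lemma \ref{l:pov}, for $|v_*|\le|v|$,
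$$\Delta\varphi_J\le\tilde\varphi_J(v)\big(-2c_0+C_Jr^{2-\kappa}e_N(z_*)^\vartheta\big),$$
where $c_0>0$ does not depend on $J$.

\emph{Step 2: the differential inequality.} Suppose that $\int e_N(z)h\le2$ at some time. Since $(2-\kappa)/(1-\vartheta)>2$, the inequalities of H\"older and Chebyshev give
$$\dot X_J\le\int\tilde\varphi_J\,h\,\Big(-2c_0+C_J\min\big(1,E/|v|^2\big)^{1-\vartheta}\Big)\d v .$$
The bracket is below $-c_0$ for $|v|\ge R_J\sqrt E$, if $R_J$ is large enough. For smaller $|v|$ we have $\tilde\varphi_J\le C_J\lambda^JE^{p_J/2}$, because $E\le E(0)$. Thus (2) holds at that time.

\emph{Step 3: continuation.} Let $J=J_0$. For small $\lambda$, let $[0,\tau_1]$ be the maximal interval on which the continuous function $\int e_N(z)h$ is at most $2$. For $i+1\le\tau_1$, integrate (2) over $[i,i+1]$. Then apply Lemma \ref{l:energy} with $p=p_J$ and small $\delta$, noting that $Y_J\ge\lambda^JM_{p_J}/J!$. This gives (3). Consequently $X_J\le X_J(0)+C\lambda^J$ on $[0,\tau_1]$, and this bound tends to $0$ with $\lambda$. By Jensen's inequality,
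$$\int e_N(z)h\le1+\sum_{1\le j<J}(J!\,X_J)^{j/J}+X_J .$$
The right-hand side is at most $3/2$ if $\lambda_1$ is small. Hence $\tau_1=\infty$.
\end{proof}

\begin{cor}\label{c:upper}
If $\kappa s<a$, then $E(\tau)\le C\exp(-c\tau^{\beta(\kappa)})$.
\end{cor}

\begin{proof}
Take $J=J_0$, $\lambda=\lambda_1/2$ and $V\ge1$. By (1), $\int_{|v|>V}\varphi_Jh\le2e^{-\lambda V^\kappa}$. By \eqref{rate},
$$Y_J\ge cV^{\kappa s-a}\big(X_J-2e^{-\lambda V^\kappa}\big)_+ .$$
By (2), $X_J\ge X_J(i+1)-CE(i)^{p_J/2}$ on $[i,i+1]$. So (3) yields, for a small constant $c_1$ independent of $V$,
$$W(i+1)+c_1V^{\kappa s-a}\big(W(i+1)-2e^{-\lambda V^\kappa}\big)\le W(i).$$
Hence $W(i)\le(1+c_1V^{\kappa s-a})^{-i}\,W(0)+2e^{-\lambda V^\kappa}$. Choose $V^\kappa=i^{\beta(\kappa)}$, for which $iV^{\kappa s-a}=V^\kappa$.
\end{proof}

\part{The adiabatic regime}

\section{Entropy production method}

In this section the assumptions of Theorem \ref{th1} hold. Decreasing $\kappa$ if necessary, we have $a/s<\kappa<2$, so Section \ref{s:mom} applies. We fix $\lambda=\lambda_1$ and set
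$$\mathcal N=\int|\xi|^{4+a}\psi\d\xi=\frac{M_{4+a}}{T^{2+a/2}} .$$

\subsection{Uniform bounds in self-similar variables}

\begin{lem}\label{l:N}
One has $\sup_{\tau\ge0}\int_\tau^{\tau+1}\mathcal N<\infty$ and $T(\tau)\le Ce^{-c\tau}$.
\end{lem}

\begin{proof}
Let $\ell=2+a/2$. Since $\kappa s>a$, the factor in \eqref{rate} is minimal at $\lambda|v|^\kappa=J$. Therefore $Y_J\ge cJ^{s-a/\kappa}X_J$, with $c$ independent of $J$. Fix $J$ so large that $c_0Y_J\ge(2\ell+1)X_J$ and $\kappa J\ge4+2a$. Recall that $-2E\le\dot E\le0$. Proposition \ref{p:exp}(2) gives
$$\frac{\mathrm d}{\mathrm d\tau}\frac{X_J}{E^\ell}\le-\frac{X_J}{E^\ell}+C,\qquad\text{hence}\qquad X_J\le CE^\ell .$$
Next, \eqref{poly} shows that $U=M_{4+2a}/E^\ell$ satisfies $\dot U\le2\ell U-c\mathcal N+C$. Splitting the integral at $|v|^a=\eta$ gives $M_{4+2a}\le\eta M_{4+a}+C_\eta X_J$, so that $U\le\eta\mathcal N+C_\eta$. For small $\eta$ we obtain
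$$\dot U+U+\frac c2\,\mathcal N\le C .$$
Thus $U$ is bounded, and the first claim follows. Lemma \ref{l:energy}, with $p=4+a$ and small $\delta$, then gives $E(\tau+1)\le(1-c)E(\tau)$.
\end{proof}

The next lemma bounds the viscous stress by the entropy production, a device familiar from hydrodynamic limits.

\begin{lem}\label{l:Pi}
One has $\Pi^2\le C\,T^{a/2}\,\mathcal N\,D$.
\end{lem}

\begin{proof}
Let $S=v_3'^2+v_{*3}'^2-v_3^2-v_{*3}^2$, so that $|S|\le|u|^2$. The computation leading to \eqref{EP} shows that $\iiint_{\theta\le\pi/2}S\,hh_*$ is a fixed positive multiple of $E-3P=3T\Pi$. Exchanging pre- and post-collisional variables, this integral equals
$$\frac12\iiint_{\theta\le\pi/2}S\,(hh_*-h'h'_*).$$
We have $B\ge c|u|^{-a}$ on this set. By the Cauchy--Schwarz inequality and \eqref{D}, the square of the integral is at most $CD\iint|u|^{4+a}hh_*\le CDM_{4+a}$.
\end{proof}

\subsection{Stability result}

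We use two known estimates for $s>0$. Let $\psi$ be a probability density with bounded energy and entropy. With constants depending only on these bounds and on $B$, one has
\begin{equation}\label{known}
\|\sqrt\psi\|^2_{H^s(|\xi|<R)}\le C_R\big(1+D(\psi)\big),\qquad\|\langle\xi\rangle^{-q}\psi\|_{L^p}\le C\big(1+D(\psi)\big),
\end{equation}
for every $R$, and for some $p>1$ and $q\in\R$ depending on $s$ and $\gamma$. The first estimate is due to Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW}, and the second to Chaker and Silvestre \cite{CS}.

\begin{lem}\label{l:comp}
Let $\psi_i$ have the mass, momentum and energy of $\M$, with bounded entropy and bounded fourth moment. If $D(\psi_i)\to0$, then $H(\psi_i)\to H(\M)$.
\end{lem}

\begin{proof}
By \eqref{known}, a subsequence converges almost everywhere and in $L^1((1+|\xi|^2)\d\xi)$. By Fatou's lemma and \eqref{D}, its limit satisfies $\psi'\psi'_*=\psi\psi_*$ almost everywhere, so the limit is $\M$. The $L^p$ bound gives $\psi_i\log\psi_i\to\M\log\M$ in $L^1_{\rm loc}$. Distinguishing $\psi_i\le\langle\xi\rangle^k$ from $\psi_i>\langle\xi\rangle^k$, we have
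$$\psi_i\log\psi_i\le k\,\psi_i\log\langle\xi\rangle+C\psi_i^p\,\langle\xi\rangle^{-k(p-1)/2}.$$
For large $k$, the integral of the right-hand side over $|\xi|>R$ tends to $0$ as $R\to\infty$, uniformly in $i$. Hence $\limsup H(\psi_i)\le H(\M)$. The reverse inequality is \eqref{relent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thresc}]
By \eqref{Hthm}, \eqref{relent} and \eqref{resc},
\begin{equation}\label{pertH}
\HH(\tau)+\int_{\tau_0}^\tau D\le\HH(\tau_0)+\int_{\tau_0}^\tau\Pi
\end{equation}
for $\tau_0=0$. Lemma \ref{l:Pi} gives $|\Pi|\le\frac12D+CT^{a/2}\mathcal N$, and the last term is integrable on $(0,\infty)$ by Lemma \ref{l:N}. So $\HH$ is bounded, and $D$ and $\Pi$ are integrable.

Let $\Lambda>0$. The times in $[\tau,\tau+1]$ at which $D+\mathcal N>\Lambda$ form a set of measure at most $C/\Lambda$. At the other times $D(\psi)=T^{a/2}D\le\Lambda T^{a/2}$. By Lemma \ref{l:comp}, $\HH$ tends to $0$ uniformly on these other times as $\tau\to\infty$. Since $\HH$ is bounded and $\Lambda$ is arbitrary, $\int_\tau^{\tau+1}\HH\to0$.

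If the solution is dissipative, \eqref{pertH} holds for almost every $\tau_0$. Averaging it over $\tau_0\in[\tau-1,\tau]$ gives $\HH(\tau)\to0$.
\end{proof}

\part{The anomalous regime}

\section{Persistence of fast particles}\label{s:low}

From now on $0<a<3$, and $h$ is any solution.

\subsection{Two inequalities for the collision operator}

The set $\{|u|\le\eta\}$ is invariant under collisions. Exchange pre- and post-collisional variables as in Lemma \ref{l:Pi}, first on $\theta>\theta_0$, and let $\theta_0\to0$. By \eqref{taylor} and \eqref{D}, for $0<\eta\le1$,
\begin{equation}\label{near}
\Big|\iint_{|u|\le\eta}\Delta\Phi\;hh_*\Big|\le C\sqrt{\eta D}\int\|D^2\Phi\|_{L^\infty(B(v,\eta))}\,h(v)\d v .
\end{equation}
Here we used $|u|^{4-a}\le\eta$. We also used that the ball of diameter $[v,v_*]$ lies in both $B(v,\eta)$ and $B(v_*,\eta)$.

Now let $\Phi=F(Z)$ with $F$ convex and nondecreasing. Suppose that $|\nabla Z|$ is bounded and that
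$$|Z(w)-Z(v)-\nabla Z(v)\cdot(w-v)|\le\ell(v)|w-v|^2\qquad\text{for all }w .$$
We write $Z=Z(v)$ and $Z_*=Z(v_*)$, and set
$$\RR(v,w)=F(Z(w))-F(Z)-F'(Z)\,\big(Z(w)-Z\big)\ge0,\qquad\G\Phi(v,v_*)=\int B\,(\Phi'-\Phi)\d\sigma .$$
Thus $\Delta\Phi=\G\Phi(v,v_*)+\G\Phi(v_*,v)$. With $\omega=\sin^2(\theta/2)$, the azimuthal mean of $v'-v$ is $-\omega u$, and $|v'-v|^2=\omega|u|^2$. Therefore
\begin{equation}\label{conv1}
\G\Phi\ge\int B\,\RR(v,v')\d\sigma-C|u|^{1-a}|\nabla\Phi(v)|-C|u|^{2-a}\ell(v)F'(Z).
\end{equation}
Adding the first-order terms of the two particles before estimating them, we also get
\begin{multline}\label{conv2}
\Delta\Phi\ge\int B\,\big(\RR(v,v')+\RR(v_*,v'_*)\big)\d\sigma-C|u|^{1-a}|\nabla\Phi(v)-\nabla\Phi(v_*)|\\
-C|u|^{2-a}\big(\ell(v)F'(Z)+\ell(v_*)F'(Z_*)\big).
\end{multline}

\subsection{Convex test functions}

Let $Z$ be positively homogeneous of degree one and smooth away from $0$, with $Z(v)\le|v|$. We may then take $\ell(v)=C/|v|$. For large $k$ and $V\ge1$, define
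$$F(z)=\int_0^zk\min(y_+,V)^{k-1}\d y,\qquad\Phi=F(Z),\qquad X=\int\Phi h .$$
Then $zF'\le kF$ and $F\le kV^{k-2}z^2$. Let
$$\kappa_0=2+a\quad\text{if }a\le2,\qquad\kappa_0=\frac4{a-1}\quad\text{if }a>2 .$$
In both cases $2<\kappa_0\le4$. Finally, put $\F=\{|u|>\frac12\max(|v|,|v_*|)\}$.

\begin{lem}\label{l:err}
Fix $\kappa\in(0,\kappa_0)$ and $\delta\in(0,1)$, and let $R=\delta k^{1/\kappa}$. There are numbers $\varepsilon_k\to0$ such that, for $k$ large, all $V\ge R$ and all $\eta_1\in(0,1]$,
$$\int Q(h,h)\Phi\ge\int_{Z\ge R}\Big(\int_\F\G\Phi\;h_*\d v_*\Big)h\d v-g\,\big(\varepsilon_kk\,X+(2R)^k\big),$$
where $g=E/\eta_1+\sqrt{\eta_1D}$. Moreover,
\begin{equation}\label{far}
\int_\F\G\Phi\;h_*\d v_*\ge\int_\F\int B\,\RR(v,v')\,h_*\d\sigma\d v_*-CF'(Z)\,|v|^{-1-a}\big(|v|^2+E\big).
\end{equation}
\end{lem}

\begin{proof}
Inequality \eqref{far} follows from \eqref{conv1}, since $|u|\ge|v|/2$ on $\F$ and $\int|u|^2h_*=|v|^2+E$.

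Let $\eta=\eta_1/k$. Put $G=F'(Z)/Z$ where $Z>0$, and $G=0$ elsewhere. Then $|D^2\Phi|\le CkG$. Also $G\le k\Phi/R^2$ where $Z\ge R$, and $G\le kZ_+^{k-2}$ everywhere. We divide the pairs $(v,v_*)$ into three symmetric sets.

\emph{Pairs with $|u|\le\eta$.} If $Z(v)\ge R$, then $G\le CG(v)$ on $B(v,\eta)$. Otherwise $G\le k(R+1)^k$ on this ball. By \eqref{near}, these pairs contribute at least
$$-C\sqrt{\eta_1D}\;k^{3/2}\big(R^{-2}X+(R+1)^k\big).$$
We have $k^{3/2}R^{-2}=o(k)$ because $\kappa<4$.

\emph{Pairs outside $\F$ with $|u|>\eta$.} Here $|v|/2\le|v_*|\le2|v|$. For $z_2\le z_1$ with $z_1>0$, one has $F'(z_1)-F'(z_2)\le k(z_1-z_2)F'(z_1)/z_1$. Hence \eqref{conv2} gives
$$\Delta\Phi\ge-Ck\,|u|^{2-a}(G+G_*).$$
By Chebyshev's inequality, the integral of $|u|^{2-a}h_*$ over these $v_*$ is at most $CE\,\eta^{-(a-2)_+}|v|^{-\min(a,2)}$. So these pairs contribute at least
$$-C\frac E{\eta_1}\Big(k^{2+(a-2)_+}R^{-2-\min(a,2)}X+k^3R^k\Big).$$
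The coefficient of $X$ in the bracket is $o(k)$ because $\kappa<\kappa_0$.

\emph{Pairs in $\F$ with $|u|>\eta$.} By symmetry they contribute $\iint\G\Phi\,hh_*$. The part with $Z(v)\ge R$ is the main term, since the condition $|u|>\eta$ is automatic there. On the part with $Z(v)<R$ we have $F'(Z)|v|^{-1-a}\le kR^k$. By the argument for \eqref{far}, that part contributes at least $-CkR^kE$.

Finally, $Ck^3(R+1)^k\le(2R)^k$ for large $k$.
\end{proof}

\subsection{Lower bounds on the energy}

We choose $Z$ according to the flow. For $(\mathrm P_0)$ and $(\mathrm C)$, let $Z=e\cdot v$, where $|e|=1$ and $A^{\mathsf T}e=0$. Then $Lv\cdot\nabla Z=0$. For $(\mathrm P_K)$ with $K\ne0$, let
\begin{equation}\label{Zshear}
Z=c_K\Big(\rho-\frac{2v_3^2}\rho+\frac\zeta2\Big),\qquad\zeta=v_2-Kv_3,\qquad\rho=\big(v_1^2+\zeta^2+v_3^2\big)^{1/2},
\end{equation}
where $c_K>0$ is so small that $Z\le|v|$. This function is positive on the plane $v_3=0$, except at the origin.

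\begin{prop}\label{p:low}
For the flows $(\mathrm P_K)$, $K\in\R$, assume that
\begin{equation}\label{Hyp}
\int_0^\infty(1+\tau)^4E\d\tau<\infty .
\end{equation}
For $(\mathrm C)$, assume that $E$ is bounded. Suppose that, at some time $\tau_*$ and for some $\kappa<\kappa_0$,
\begin{equation}\label{seed}
\int_{Z>z}h(\tau_*)\ge\exp(-C_0z^\kappa)\qquad\text{for all large }z .
\end{equation}
Then, for all large $t$,
$$E\ge e^{-C\tau^{\beta(\kappa)}}\ \text{ for }(\mathrm P_0),\qquad E\ge\tau^{-C}\ \text{ for }(\mathrm P_K),\ K\ne0,\qquad E\ge c\ \text{ for }(\mathrm C).$$
\end{prop}

\begin{proof}
\emph{Step 1: reduction.} In the planar case $|\dot E|\le CE$, so $E$ is bounded in all cases. By \eqref{Hthm} and \eqref{relent},
$$\int_0^tnD\le C\big(1+\log(1+t)\big).$$
Take $\eta_1=(1+\tau)^{-4}$ for the planar flows and $\eta_1=1$ for $(\mathrm C)$. Then $\int g\d\tau<\infty$ over the whole range of $\tau$. In the planar case this follows from \eqref{Hyp} and $\sqrt{\eta_1D}\le(1+\tau)^{-2}(1+D)$. For $(\mathrm C)$ it follows from $\sqrt D\le(1+t)^{1/2}+(1+t)^{-1/2}D$ and $\mathrm d\tau=n\d t$.

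Fix $\delta=\frac12e^{-C_0-3}$, and let $k$ be large and $V\ge k^{1/\kappa}$. By \eqref{seed}, $X(\tau_*)\ge k^{k/\kappa}e^{-C_0k}$. In each case we shall prove that
\begin{equation}\label{ode}
\dot X\ge-(\alpha+\varepsilon_kkg)X-g\,(2R)^k
\end{equation}
for a constant $\alpha=\alpha(k,V)$. If $\alpha\tau\le k$, integration gives
$$X(\tau)\ge k^{k/\kappa}\big(e^{-(C_0+2)k}-C(2\delta)^k\big)\ge\tfrac12\,k^{k/\kappa}e^{-(C_0+2)k}.$$
Since $X\le kV^{k-2}E$, it follows that
\begin{equation}\label{concl}
E(\tau)\ge\frac{V^2}{2k}\Big(\frac{k^{1/\kappa}}V\Big)^ke^{-(C_0+2)k}\qquad\text{whenever }\alpha\tau\le k .
\end{equation}

\emph{Step 2: the flows $(\mathrm P_0)$ and $(\mathrm C)$.} The drift does not contribute to $\dot X$. Let $Z(v)\ge R$. By Jensen's inequality, the azimuthal mean of $\Phi(v')$ is at least
$$F\big(Z-\omega\,e\cdot u\big)\ge\Phi(v)\Big(1-\min\big(1,k\omega|e\cdot u|/Z\big)\Big).$$
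On $\F$ we have $|u|\ge R/2$, and $|e\cdot u|\le Z+|v_*|$. So \eqref{ang} gives
$$\G\Phi\ge-Ck^sR^{-a}\big(1+|v_*|\big)\Phi(v).$$
By Lemma \ref{l:err}, \eqref{ode} holds with $\alpha=Ck^{s-a/\kappa}=Ck^{1-1/\beta(\kappa)}$. Take $V=k^{1/\kappa}$. For $(\mathrm P_0)$, apply \eqref{concl} with $k=(C\tau)^{\beta(\kappa)}$. For $(\mathrm C)$ the clock $\tau$ is bounded, so one fixed large $k$ works for all times.

\emph{Step 3: planar shear.} In the coordinates $(v_1,\zeta,v_3)$ we have $Av\cdot\nabla=v_3\partial_3$. Hence
$$-Av\cdot\nabla Z=c_K\Big(\frac{3v_3^2}\rho-\frac{2v_3^4}{\rho^3}\Big)\ge c\,\frac{v_3^2}{|v|}.$$
In particular the drift contributes nonnegatively everywhere.

On the plane $v_3=0$ we have $\nabla Z=c_K(v_1/|v|,\,y,\,-Ky)$, where $y=v_2/|v|+1/2$. This vector is never parallel to $v$. Indeed, that would force $y=0$. But then $v_1v_2\ne0$, while $\nabla Z$ is a nonzero multiple of $(1,0,0)$.

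For $v_*=0$, the point $v'$ runs over a sphere whose tangent plane at $v$ is orthogonal to $v$. Therefore $Z(v')>Z(v)$ for some small deflection. By compactness and homogeneity there is $\delta_1\in(0,1/2)$ with the following property. If $|v_3|\le\delta_1|v|$ and $|v_*|\le\delta_1|v|$, then $Z(v)\ge\delta_1|v|$, and
\begin{equation}\label{kick}
Z(v')\ge Z(v)+\delta_1|v|
\end{equation}
on a set of $\sigma$ contained in $\{\theta\le\pi/2\}$ and of measure at least $\delta_1$.

Let $Z(v)\ge R$, and put
$$\Lambda(v)=-Av\cdot\nabla\Phi+\int_\F\G\Phi\,h_*\d v_* .$$
The negative term in \eqref{far} is at most $C|v|^{1-a}F'(Z)$ in size. We distinguish three cases.
\begin{itemize}
\item[--] If $|v_3|>\delta_1|v|$, then $\Lambda\ge F'(Z)\,(c|v|-C|v|^{1-a})\ge0$ for large $k$, since $|v|\ge R$.
\item[--] Let $|v_3|\le\delta_1|v|$ and $Z\le V/2$. Whenever \eqref{kick} holds,
$$\RR(v,v')\ge\int_{Z+\delta_1|v|/2}^{Z+\delta_1|v|}\big(F'(z)-F'(Z)\big)\d z\ge\frac{\delta_1|v|}2\Big(\big(1+\tfrac{\delta_1}2\big)^{k-1}-1\Big)F'(Z).$$
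For large $k$, the set $\{|v_*|\le\delta_1|v|\}$ has $h$-mass at least $1/2$. It lies in $\F$, and $B\ge c|v|^{-a}$ on it. Thus \eqref{far} gives $\Lambda\ge0$ for large $k$.
\item[--] If $|v_3|\le\delta_1|v|$ and $Z>V/2$, then $V/2\le|v|\le Z/\delta_1$. So $\Lambda\ge-CkV^{-a}\Phi$.
\end{itemize}
By Lemma \ref{l:err}, \eqref{ode} holds with $\alpha=CkV^{-a}$. Fix a large $k$ and apply \eqref{concl} with $V=(C\tau)^{1/a}$.
\end{proof}

\section{Back to the original variables}\label{s:back}

\begin{proof}[Proof of Theorem \ref{th1}]
By \eqref{resc} and Theorem \ref{thresc}, $e^{2\tau/3}T$ converges to some $\Theta\in(0,\infty)$. Lemmas \ref{l:N} and \ref{l:Pi} then give
$$\int_\tau^\infty|\Pi|\le C\Big(\int_0^\infty D\Big)^{1/2}\Big(\int_\tau^\infty T^{a/2}\mathcal N\Big)^{1/2}\le Ce^{-a\tau/6}.$$
As $e^\tau=1+t$, this is the stated expansion. The remaining claims follow from Theorem \ref{thresc} and the Csisz\'ar--Kullback inequality.
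\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
If \eqref{Hyp} fails for a planar flow, then $\limsup\tau^6E=\infty$, and (1) and (2) hold. If $E$ is unbounded for $(\mathrm C)$, then (3) holds. Otherwise we apply Proposition \ref{p:low}. Its hypothesis \eqref{seed} holds for every $\kappa\in(2,\kappa_0)$ by Proposition \ref{p:gauss} below. For (1) we use that $\beta(\kappa)\to\beta_*$ as $\kappa\downarrow2$.

Suppose that $\psi(t)\to\M$ weakly. Since the energies are equal, all second moments converge as well. Then \eqref{Tlaw} and $|L|\le C/(1+t)$ give $T=n^{2/3}t^{o(1)}$. This contradicts each of (1), (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
In both cases Corollary \ref{c:upper} gives the upper bound on $T$, and in particular \eqref{Hyp}. In case (1) we use it for every $\kappa<2$. The lower bound follows from Proposition \ref{p:low}. In case (1), \eqref{seed} holds for every $\kappa>2$ by Proposition \ref{p:gauss}. In case (2) it holds with $\tau_*=0$ by assumption.
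\end{proof}

\appendix

\section{Gaussian-like lower bounds}\label{s:app}

We work on $0\le t\le1$. There $L$ and $E$ are bounded, $n\asymp1$, and $D$ is integrable.

\begin{prop}\label{p:gauss}
Let $h$ be any solution and let $\kappa>2$. Let $Z$ be a nonzero linear form or the function \eqref{Zshear}. There are $t_*\in(0,1]$ and $C_0$ such that $\int_{Z>z}h(t_*)\ge\exp(-C_0z^\kappa)$ for all large $z$.
\end{prop}

The proof iterates the following spreading estimate.

\begin{lem}\label{l:spread}
Let $k\ge6$, $R\ge2$ and $0<m\le1$. Let $\chi\in C^2_c(B(0,R))$ satisfy $0\le\chi\le1$ and $\|\chi\|_{C^2}\le R$. Suppose that, for all $t\in[t',t'']\subset[0,1]$,
$$\iiint_{B(0,R)^2\times\mathbb S^2}\mathbf 1_{\{\chi(v')=1\}}\,hh_*\ge m .$$
Then, for $t\in[t',t'']$,
$$\int\chi^kh(t)\ge\big(c_kR^{-8}m\,(t-t')\big)^{k/(k-4)}.$$
\end{lem}

\begin{proof}
Constants may depend on $k$. Take $Z=\chi$ and $F(z)=z_+^k$. Let $X=\int\chi^kh\le1$ and $\eta=X^{1/k}/(2R)$. (If $X=0$, let $\eta\downarrow0$ in what follows.) By Jensen's inequality, $\int\chi^{k-2}h\le X^{1-2/k}$.

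The drift contributes at least $-CR^2X^{1-2/k}$ to $\mathrm dX/\mathrm dt$. On $B(v,\eta)$ we have $|D^2\chi^k|\le CR^2(\chi(v)+R\eta)^{k-2}$. By \eqref{near}, the pairs with $|u|\le\eta$ therefore contribute at least
$$-CR^2\sqrt D\,X^{1-2/k}\ge-DX-CR^4X^{1-4/k}.$$

For $|u|>\eta$ we use \eqref{conv2}. Its negative terms are bounded by $CR^2|u|^{2-a}(\chi^{k-2}+\chi_*^{k-2})$. For $|v|\le R$ we have $\int_{|u|>\eta}|u|^{2-a}h_*\le CR^2/\eta$. So these terms contribute at least $-CR^5X^{1-3/k}$.

It remains to estimate the positive terms. Discard the pairs with $\max(\chi,\chi_*)\ge1/2$, whose mass is at most $CX$. For the others, $\chi(v')=1$ implies $|u|>\eta$. It also implies $\RR(v,v')\ge1/2$ and $\RR(v_*,v')\ge1/2$. Changing $\sigma$ into $-\sigma$ exchanges $v'$ and $v'_*$, so the whole sphere is accounted for by $\theta\le\pi/2$. Since $B\ge cR^{-3}$ for these pairs, we obtain altogether
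$$\frac{\mathrm dX}{\mathrm dt}\ge cR^{-3}m-DX-CR^5X^{1-4/k}.$$
The function $Y=X\exp\int_{t'}^tD$ is comparable to $X$. It satisfies $\mathrm dY/\mathrm dt\ge cR^{-3}m/2$ whenever $Y\le(c'R^{-8}m)^{k/(k-4)}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gauss}]
Choose $q\in(1,\sqrt2)$ and $k\ge6$ such that $2k/(k-4)\le q^\kappa$. For unit vectors $e$, set
$$S_j(e)=\{e\cdot v>z_j,\ |v|<R_j\},\qquad z_j=q^jz_0,\qquad R_j=2^jR_0 .$$
Since $h_0$ is a density with zero mean, it charges every half-space $\{e\cdot v>0\}$. By weak continuity and compactness of the sphere, we can choose $z_0,R_0,t_*>0$ such that $\int_{S_0(e)}h(t)$ is bounded below, uniformly in $e$ and in $t\le t_*$. Let
$$t_j=(1-2^{-j})\,t_*,\qquad m_j=\inf\Big\{\int_{S_j(e)}h(t):\ |e|=1,\ t_j\le t\le t_*\Big\}.$$

Given $e$, choose a unit vector $e^\perp\perp e$ and put $e_\pm=(e\pm e^\perp)/\sqrt2$. Let $v\in S_j(e_+)$ and $v_*\in S_j(e_-)$. Since $e^\perp\cdot u\le|u|\le2R_j$,
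$$e\cdot v'\ge\frac{e_+\cdot v+e_-\cdot v_*}{\sqrt2}-R_j(1-e\cdot\sigma)\ge\sqrt2\,z_j-R_j(1-e\cdot\sigma).$$
Also $|v'|\le\sqrt2R_j$. With $q'=(q+\sqrt2)/2$, the point $v'$ therefore lies in
$$\{e\cdot v\ge q'z_j,\ |v|\le\sqrt2R_j\}$$
for a set of $\sigma$ of measure at least $c2^{-j}$. Choose $\chi$ equal to $1$ on the displayed set and supported in $S_{j+1}(e)$, with $C^2$ norm bounded independently of $j$. Lemma \ref{l:spread}, applied on $[t_j,t_*]$ with $R=C2^j$, gives
$$m_{j+1}\ge\big(c^{\,j+1}m_j^2\big)^{k/(k-4)}.$$
Hence $-\log m_j\le C\big(2k/(k-4)\big)^j\le Cz_j^\kappa$. This proves the result for linear $Z$.

Let now $Z$ be given by \eqref{Zshear}. The open cone $\{Z>0\}$ contains a plane minus the origin, so it meets every half-space $\{w\cdot v>0\}$ with $v\neq0$. For $v_*=0$, the points $v'$ cover all directions in this half-space. By compactness there is $\delta>0$ such that, whenever $|v_*|\le\delta|v|$, one has $Z(v')\ge\delta|v|$ for a set of $\sigma$ of measure at least $\delta$.

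Take $v\in S_j(e)$ and $|v_*|\le\delta z_j$. The latter set has mass at least $1/2$ for large $j$. Apply Lemma \ref{l:spread} once more, with $\chi=1$ on $\{Z\ge\delta z_j,\ |v|\le2R_j\}$ and $\chi$ supported in $\{Z>\delta z_j/2\}$. We obtain
$$\int_{Z>\delta z_j/2}h(t_*)\ge(c^{\,j}m_j)^{k/(k-4)}\ge\exp(-Cz_j^\kappa),$$
which completes the proof.
\end{proof}

\end{document}
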